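\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{notation}{Notation}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\D}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\y}{\mathbf y}
\newcommand{\bc}{\mathbf c}
\newcommand{\be}{\mathbf e}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\gge}{\succcurlyeq}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
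\DeclareMathOperator{\vol}{vol}

\title{Mixed moments of $2$-torsion and $3$-torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We obtain an asymptotic formula for every mixed moment $\sum h_2(D)^sh_3(D)$ of the class groups of quadratic fields. More generally, we show that the $3$-torsion correlates with no multiplicative function of the discriminant that is bounded on the primes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $h_n(D)$ count the ideal classes of $\Q(\sqrt D)$ whose order divides $n$, and let $\D^\pm(X)$ consist of the fundamental discriminants with $0<\pm D\leq X$. Genus theory reads off $h_2(D)$ from the prime factors of $D$. No such formula is known for $h_3(D)$, whose mean over $\D^\pm(X)$ was shown by Davenport and Heilbronn \cite{DH} to tend to
\[
\mu^+=4/3,\qquad \mu^-=2.
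\]
The heuristics of Cohen--Lenstra \cite{CL} and Gerth \cite{Ge} suggest that the two quantities are independent.

Chan, Koymans, Pagano and Sofos \cite{CKPS} tested this on the mixed moments $\sum h_2(D)^sh_3(D)$, and determined their order of magnitude for all $s>0$. Koymans, Pagano and Sofos \cite{KPS} did the same for $\sum h_{3\cdot2^k}(D)$. In 2025, Koymans, Lemke Oliver, Sofos and Thorne \cite{KLST} found the asymptotic formula for $s=1$, that is, for the $6$-torsion. We find it for every $s$.

\begin{theorem}\label{t:moments}
Fix $s\in\R$, and put
\[
y=2^s,\qquad C(y)=\frac1{\Gamma(y+1)}\prod_p\Big(1+\frac yp\Big)\Big(1-\frac1p\Big)^y.
\]
Then, as $X\to\infty$,
\begin{align*}
\sum_{D\in\D^-(X)}h_2(D)^sh_3(D)&\sim C(y)X(\log X)^{y-1},\\
\sum_{D\in\D^+(X)}h_2(D)^sh_3(D)&\sim \frac{2}{3y}\,C(y)X(\log X)^{y-1}.
\end{align*}
In both cases the mean of $h_2^sh_3$ is asymptotic to the mean of $h_2^s$ times the mean of $h_3$.
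\end{theorem}

\begin{remark}[Previously known cases]
To our knowledge these are $s=0$ and $s=1$. The function $h_2^s$ resembles the $y$-fold divisor function, so for integral $y$ the hyperbola method asks for level of distribution $1-1/y$ for $h_3$. Level $1/2$ is available \cite{BTT}, and \cite{KLST} succeeds at this borderline by means of Hooley's $\Delta$-function. Our argument works with any positive level, but it needs an estimate for \emph{pairs} of cubic fields. For moments of $h_3$ itself see Heath-Brown--Pierce \cite{HP}. Pagano has announced that the second moment is bounded for imaginary fields. We know of this only through \cite[Remark 7.1]{tame} and do not use it.
\end{remark}

\begin{remark}[Idea of the proof]
Following Daboussi, K\'atai \cite{Ka} and Bourgain--Sarnak--Ziegler \cite{BSZ}, we split off a small factor of $D$ and apply Cauchy's inequality. This leads to pairs of binary cubic forms $f,g$ of discriminants $k_1n$ and $k_2n$. Once the leading coefficient $a$ of $f$ is fixed, such a pair determines an orbit of a unitary group $\mathrm{PU}_3$ on the isotropic planes in its $8$-dimensional representation. The planes come from the Clifford algebra of $g$, studied by Heerema \cite{He} and Haile \cite{Ha}.

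The number of orbits is bounded by the integral of a theta series on $\mathrm{Spin}_8$ over closed orbits of $\mathrm{PU}(2,1)$, whose volumes grow with $a$. These equidistribute by the theorem of Einsiedler, Margulis and Venkatesh \cite{EMV}. The constant then comes from Tamagawa numbers and local masses, in the manner of Weil \cite{We} and Bhargava--Shankar \cite{BS}. A separate, elementary argument disposes of the cusp.
\end{remark}

\subsection{Multiplicative weights}
Theorem \ref{t:moments} is a special case of the following result.

\begin{theorem}\label{t:mult}
Fix $A>0$. Let $\lambda(p)$ be any complex numbers with $|\lambda(p)|\leq A$, and put $\lambda(D)=\prod_{p\mid D}\lambda(p)$. Then
\[
\sum_{D\in\D^\pm(X)}\lambda(D)h_3(D)=\mu^\pm\sum_{D\in\D^\pm(X)}\lambda(D)+O_A\Big(\frac{X(\log\log X)^A}{\log X}\Big).
\]
\end{theorem}

The error is small enough to reveal lower order terms. The moments in Theorem \ref{t:moments} inherit from genus theory every term $X(\log X)^\alpha$ with $\alpha>-1$. For instance,
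\[
\sum_{D\in\D^-(X)}h_6(D)=C(2)X\log X+C'X+O\big(X(\log\log X)^2/\log X\big)
\]
for a constant $C'$, whereas the error in \cite{KLST} is $O(X(\log\log X)^{7/2})$. The weight may also vanish at some primes and may depend on $X$. Thus the Davenport--Heilbronn mean persists for discriminants that are sums of two squares, and for discriminants without prime factors above $X^\varepsilon$.

\subsection{The $4$-rank}
Gerth \cite{Ge} studied the $4$-rank among fields with a fixed number of ramified primes. In that setting we can go beyond genus theory.

\begin{theorem}\label{t:four}
Fix integers $r\geq2$ and $j\geq0$. Let $D$ run through the elements of $\D^\pm(X)$ with $r$ distinct prime factors whose narrow class group has $4$-rank $j$. Then
\[
\sum_D\big(h_3(D)-\mu^\pm\big)\ll_r\frac{X(\log\log X)^{r-2}\log\log\log X}{\log X}.
\]
Consequently, among fields with $r$ ramified primes, the mean size of the $12$-torsion of the narrow class group is asymptotic to $\mu^\pm$ times that of the $4$-torsion.
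\end{theorem}

The method does not reach $r=1$, nor the mean of $h_{12}$ over all discriminants.

\subsection{Bilinear sums}
All three theorems rest on the next one.

\begin{theorem}\label{t:bil}
There is an absolute constant $\kappa>0$ such that for each $A\geq1$ there is $A'>0$ with the following property. Suppose that $|\alpha_n|\leq A^{\omega(n)}$ and $|\beta_k(n)|\leq A^{\omega(k)}$, and that $\beta_k(n)$ depends only on $k$ and on the symbols $(\frac np)$ with $p\mid k$. Then
\[
\sum_{\substack{(\log X)^{A'}<k\leq X^\kappa\\ \gcd(k,6)=1}}\ \sum_{n:\ kn\in\D^\pm(X)}\alpha_n\beta_k(n)\big(h_3(kn)-\mu^\pm\big)\ll_A\frac X{(\log X)^A}.
\]
\end{theorem}

\begin{notation}
We fix a sign, put $\rho=\mu^\pm-1$, assume that $X$ is large, and set
\[
\cL=\exp((\log X)^{1/3}),\qquad Z=\exp((\log X)^{1/2}).
\]
The constant $\kappa$ is small and is chosen last. We write $x\lle y$, or $y\gge x$, if $x\ll X^{C\kappa}y$ for an absolute constant $C$. In particular $\cL$, $Z$ and the divisor function of any integer up to $X^{O(1)}$ are $\lle1$. The determinant of two plane vectors is $[v,w]$. A bar over $z$ or $W$ is a label, and need not mean complex conjugation.
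\end{notation}

\subsection*{Structure of the paper}
Section \ref{s:pre} collects the results that we quote. In \S\ref{s:stat} we state a correlation estimate, Proposition \ref{p:corr}, and deduce the four theorems from it. The remaining sections prove this proposition: \S\ref{s:cusp} removes the cuspidal pairs, \S\ref{s:planes} converts the others into isotropic planes, and \S\ref{s:equi} counts the planes.

\section{Prerequisite lemmas}\label{s:pre}

\subsection{Binary cubic forms}\label{s:forms}
We recall some consequences of the correspondence between cubic forms and cubic rings \cite{DH,BST}. Let $D\neq1$ be fundamental. There are $h_3(D)-1$ classes of irreducible integral binary cubic forms of discriminant $D$ under $\SL_2(\Z)$, two for each cubic field. Their stabilisers in $\SL_2(\Q)$ are trivial.

A form over $\Z_p$ whose discriminant is fundamental at $p$ corresponds to a maximal order. So any element of $\SL_2(\Q_p)$ relating two such forms lies in $\SL_2(\Z_p)$. Such a form is not a multiple of a cube modulo $p$. For a given such discriminant, the $\SL_2(\Z_p)$-classes satisfy
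\begin{equation}\label{e:mass}
\sum1/\#\mathrm{Stab}=1:
\end{equation}
there are three classes with stabiliser of order $3$ if it is a square, and otherwise one class with trivial stabiliser. Over $\R$ the corresponding sum is $\rho$.

A form $f=ax^3+bx^2y+cxy^2+dy^3$ has covariants $P_f$ and $U_f$ of degrees $2$ and $3$, with leading coefficients
\[
P=b^2-3ac,\qquad U=2b^3-9abc+27a^2d,
\]
and $4P_f^3-U_f^2=27\Disc(f)f^2$. Put $\varpi_f=\sqrt{-27\Disc f}$. There are linear forms $z_f,\bar z_f$, of determinant $\pm\varpi_f/3$, such that
\begin{equation}\label{e:cardano}
z_f\bar z_f=P_f,\qquad z_f^3+\bar z_f^3=U_f,\qquad z_f^3-\bar z_f^3=\varpi_ff.
\end{equation}
Define the matrix $J_f$ by $[J_fv,v']=P_f(v+v')-P_f(v)-P_f(v')$. It multiplies $z_f$ and $\bar z_f$ by $\pm\varpi_f/3$, with opposite signs. If $f$ has coefficients $\lle B$ and $|\Disc f|\gge B^4$, then \eqref{e:cardano} shows that the matrix $(z_f,\bar z_f)/B$ and its inverse have entries $\lle1$.

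Now let $f$ be integral and irreducible, of fundamental discriminant. The coefficients of $z_f,\bar z_f$ are algebraic integers. An automorphism of $\overline\Q$ multiplies these two forms by inverse cube roots of unity, and it also swaps them if it negates $\varpi_f$. For $v\in\Q^2$,
\begin{equation}\label{e:int}
z_f(v),\bar z_f(v)\text{ algebraic integers}\quad\Longrightarrow\quad v\in\tfrac16\Z^2,
\end{equation}
because $P_f$, which has discriminant $-3\Disc f$, is then integral on $\Z^2+\Z v$. For $v\neq0$ the polynomial $\theta^3-3P_f(v)\theta+U_f(v)$ defines the cubic field of $f$. Finally, if $p\geq5$ divides $\Disc f$, there is a unique linear form $\ell_f\neq0$ modulo $p$ with
\begin{equation}\label{e:ell}
P_f\equiv\ell_f^2,\qquad U_f\equiv2\ell_f^3\pmod p.
\end{equation}
If $f\equiv ax^3+bx^2y$, then $\ell_f=bx$.

\subsection{First moments}
The first assertion below follows from \cite[Theorem 1.3]{BTT} and the count of quadratic fields in the same paper. The second is contained in \cite[Theorem 1.3]{CKPS}.

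\begin{lemma}\label{l:first}
Let $q$ be square-free, and restrict $D\in\D^\pm(X)$ by conditions on its classes in $\Q_p^*/\Q_p^{*2}$ for $p\mid q$. Then $\sum_D(h_3(D)-\mu^\pm)\ll q^{O(1)}X^{5/6}$. Moreover, for fixed $A\geq1$,
\[
\sum_{D\in\D^\pm(X)}A^{\omega(D)}h_3(D)\ll X(\log X)^{A-1}.
\]
\end{lemma}

The condition $p\mid D$ has density $1/(p+1)$. Hence the upper bound sieve gives, for fixed $r\geq1$ and square-free $k\leq X^\kappa$,
\begin{equation}\label{e:sieve}
\sum_{\substack{D\in\D^\pm(X),\ k\mid D\\ p\mid D,\ p\nmid k\ \Rightarrow\ p>X^{\kappa/r}}}h_3(D)\ll\frac X{k\log X}.
\end{equation}

\begin{definition}[Typical classes]
A class of irreducible integral forms of fundamental discriminant $D$ is \emph{typical} if the following hold.
\begin{enumerate}
\item[(T1)] It contains a form with coefficients at most $\cL|D|^{1/4}$ in absolute value.
\item[(T2)] If $a$ is the leading coefficient of a member with coefficients at most $\cL^{10}X^{1/4}$, then the $Z$-smooth part of $a$ is at most $X^\kappa$, and no prime $p>Z$ satisfies $p^2\mid a$ or $p\mid\gcd(a,D)$.
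\end{enumerate}
We write $h^\flat(D)$ for the number of typical classes.
\end{definition}

\begin{lemma}\label{l:typ}
For fixed $A\geq1$ we have
\[
\sum_{D\in\D^\pm(X)}A^{\omega(D)}\big(h_3(D)-1-h^\flat(D)\big)\ll X\cL^{-1/4}.
\]
\end{lemma}

\begin{proof}
By reduction theory, a class with $|D|\asymp Y$ meets a box with sides $O(Y^{1/4})(t^{-3},t^{-1},t,t^3)$ for some dyadic $t\geq1$. The substitutions $x\mapsto x+jy$ give $\gg t^2$ members of the class in such a box, and the box holds $O(Y)$ forms with $a\neq0$. Failure of (T1) forces $t^3\gg\cL$, so it occurs for $O(X\cL^{-2/3})$ classes.

By Rankin's trick, the number of forms that violate (T2) is
\[
\ll\cL^{40}X\big(X^{-\kappa/\log Z}(\log Z)^{O(1)}+Z^{-1}\big)\ll X/\cL.
\]
Cauchy's inequality and Lemma \ref{l:first} now allow us to insert the weight $A^{\omega(D)}$.
\end{proof}

\subsection{Closed orbits}
Let $\mathcal X=(\SL_8(\R)/\SL_8(\Z))^{10}$ be the space of $10$-tuples of lattices in $\R^8$, each taken up to scaling. The \emph{height} of a lattice is the reciprocal of the length of its shortest non-zero vector.

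\begin{theorem}[{\cite[Theorem 1.3 and \S3]{EMV}}]\label{t:EMV}
Let $H_0\subset\SL_8(\R)^{10}$ be a connected semisimple subgroup without compact factors and with finite centraliser. Only finitely many closed subgroups contain $H_0$. There are $\eta_0,V_1>0$, a Sobolev norm $\mathcal S$ and a compact set $\mathcal X_0\subset\mathcal X$ with the following properties. If $\nu$ is the invariant probability measure on a closed orbit $H_0x$, then $\nu(\mathcal X_0)\geq9/10$. Further, for each $\mathsf V\geq V_1$ there is a subgroup $S\supset H_0$ such that $Sx$ is closed, has volume at most $\mathsf V$, and has invariant probability measure $\nu_{Sx}$ satisfying
\[
|\nu(\phi)-\nu_{Sx}(\phi)|\leq\mathsf V^{-\eta_0}\mathcal S(\phi)\qquad(\phi\in C_c^\infty(\mathcal X)).
\]
\end{theorem}

If $\phi$ is supported at height at most $R$, then $\mathcal S(\phi)$ is $O(R^{O(1)})$ times the supremum of the derivatives of $\phi$ up to a fixed order.

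\section{Arithmetic statistics}\label{s:stat}

Let $k_1\equiv k_2\pmod8$ be positive square-free integers, coprime to $6$ and at most $X^\kappa$. Let $\cN$ be the set of $n$ such that $k_1n$ and $k_2n$ are fundamental and the symbols $(\frac np)$, for $p\mid k_1k_2$, take prescribed values. Its closure in $\Z_p$ is denoted by $\cN_p$.

\begin{proposition}\label{p:corr}
Let $X^{1/2}\leq N\leq X/\max(k_1,k_2)$, and let $I$ be an interval with $\pm I\subset[N,2N]$. Then
\[
\sum_{n\in\cN\cap I}h^\flat(k_1n)h^\flat(k_2n)\leq\rho^2\,\#(\cN\cap I)+O\big(N/\cL+\mathbf 1_{k_1=k_2}N\big).
\]
\end{proposition}

\subsection{Proof of Theorem \ref{t:bil}}
By Lemmas \ref{l:first} and \ref{l:typ} we may discard $|n|\leq X^{1/2}$ and replace $h_3-\mu^\pm$ by $e=h^\flat-\rho$. We restrict $k$ to a class modulo $8$, and $k$ and $|n|$ to dyadic ranges $[K,2K]$ and $[N,2N]$ with $KN\leq X$. On splitting $\beta$ into four parts we may assume that $\beta\geq0$. By Cauchy's inequality, the square of the resulting sum is
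\[
\ll N(\log X)^{O_A(1)}\sum_{k_1,k_2}\sum_n\beta_{k_1}(n)\beta_{k_2}(n)e(k_1n)e(k_2n).
\]
For each $k_1,k_2$ the range of $n$ is a union of $2^{\omega(k_1k_2)}$ sets $\cN\cap I$, on each of which the weight is a non-negative constant. Proposition \ref{p:corr} and Lemma \ref{l:first} give
\[
\sum_{n\in\cN\cap I}e(k_1n)e(k_2n)\leq\rho\sum_{i=1,2}\sum_{n\in\cN\cap I}(h_3-1-h^\flat)(k_in)+O\big(N/\cL+\mathbf 1_{k_1=k_2}N\big).
\]
We sum over $k_1,k_2$ and use Lemma \ref{l:typ} again. The square is then
\[
\ll X^2(\log X)^{O_A(1)}(\cL^{-1/4}+K^{-1}),
\]
which suffices if $A'$ is large.\qed

\subsection{Proof of Theorem \ref{t:mult}}
Let $K_0=(\log X)^{A'}$, with $A'$ given by Theorem \ref{t:bil} for the parameter $A+2$. Multiply together the prime factors $p\geq5$ of $D$, in increasing order, until the product $k$ first exceeds $K_0$.

Suppose that this never happens, or that $k>X^\kappa$. Then the primes $p\mid D$ up to $X^{\kappa/2}$ have product $k'\leq6K_0$. By \eqref{e:sieve}, such $D$ contribute
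\[
\ll\frac X{\log X}\sum_{k'\leq6K_0}\frac{\mu(k')^2A^{\omega(k')}}{k'}\ll\frac{X(\log\log X)^A}{\log X}
\]
to $\sum\lambda(D)(h_3(D)-\mu^\pm)$.

The other $D$ are uniquely of the form $kn$, with $\gcd(k,6)=1$, $k/p_k\leq K_0<k\leq X^\kappa$ and $p_k<p'_n$. Here $p_k$ is the largest prime factor of $k$, and $p'_n$ is the least prime factor $\geq5$ of $n$, or $\lfloor X\rfloor$ if there is none. Fourier inversion for the integer $p_n'-p_k$ separates the variables in the last condition, at the cost of a factor $O(\log X)$. Since $\lambda(D)=\lambda(k)\lambda(n)$, Theorem \ref{t:bil} applies.\qed

\subsection{Proof of Theorem \ref{t:moments}}
The Selberg--Delange method gives
\[
\sum_{D\in\D^\pm(X)}y^{\omega(D)}\sim\tfrac12yC(y)X(\log X)^{y-1}.
\]
For $D<0$ we have $h_2(D)^s=y^{\omega(D)-1}$, and we apply Theorem \ref{t:mult} with $\lambda(p)=y$. For $D>0$ we have $h_2(D)^s=y^{\omega(D)-2}$, unless $D$ has no prime factor $\equiv3\pmod4$, in which case it is $y^{\omega(D)-1}$. A second application of Theorem \ref{t:mult} shows that the exceptional $D$ contribute $O(X(\log X)^{y/2-1})$.\qed

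\subsection{Proof of Theorem \ref{t:four}}
Let $k$ be the product of the primes $p\mid D$ up to $X^{\kappa/r}$. By \eqref{e:sieve} we may assume that $k$ has exactly $r-1$ prime factors, all larger than $(\log X)^{A'}$. Then $D=kn$ is odd and $|n|$ is a prime exceeding $X^{\kappa/r}$. The R\'edei matrix of $D$, and with it the narrow $4$-rank \cite{Ge}, is determined by $k$ and the symbols $(\frac np)$ for $p\mid k$. So Theorem \ref{t:bil} gives the estimate. The last assertion follows because there are $\asymp X(\log\log X)^{r-1}/\log X$ fields with $r$ ramified primes.\qed

\section{Cuspidal pairs}\label{s:cusp}

From now on we keep the setting of Proposition \ref{p:corr} and put $B=N^{1/4}$. A \emph{pair} consists of two typical classes, of discriminants $k_1n$ and $k_2n$, with $n\in\cN\cap I$. We represent them by forms $f,g$ with coefficients $\lle B$, and we write $\varpi=\varpi_f$.

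\subsection{A lattice of rank four}
For $\xi\in\Q^2\otimes\Q^2$ put
\[
z_2=(z_f\otimes z_g)\xi,\quad\bar z_2=(\bar z_f\otimes\bar z_g)\xi,\quad z_3=(z_f\otimes\bar z_g)\xi,\quad\bar z_3=(\bar z_f\otimes z_g)\xi,
\]
and $r_i=\max(|z_i|,|\bar z_i|)/B$. Let $\cM$ be the lattice of those $\xi$ for which the four numbers are algebraic integers.

The algebra $\cK=\Q[x]/(x^2-k_1k_2)$ acts on $\Q^2\otimes\Q^2$ through $x=J_f\otimes J_g/3n$. It scales $(z_2,\bar z_2)$ and $(z_3,\bar z_3)$ by its two homomorphisms to $\R$, and we use these to write elements of $\cK$ as pairs. Thus $\cM$ is a module over the maximal order $\cO$ of $\cK$.

In the coordinates $z_i,\bar z_i$, the lattice $\Z^2\otimes\Z^2$ has covolume $\lle N^2$. Its index in $\cM$ is $\gg N$, since $J_f\otimes J_g/n$ preserves $\cM$ and $J_f\otimes J_g$ is non-zero modulo every $p\geq5$. So $\cM$ has covolume $\lle B^4$.

\begin{definition}
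Let $1\leq R\leq X$. A pair is \emph{cuspidal} if some non-zero $\xi\in\cM$ has $r_2,r_3\leq1/R$.
\end{definition}

This does not depend on the representatives. If the pair is not cuspidal, Minkowski's second theorem shows that
\begin{equation}\label{e:round}
\cM\text{ contains four independent vectors with }r_2,r_3\lle R^3.
\end{equation}

Given $\xi\in\cM$ and $v\in\Z^2$, put $z_1=z_f(v)$ and $\bar z_1=\bar z_f(v)$. For $\{i,j,l\}=\{1,2,3\}$ define
\begin{gather*}
a_i=\frac{z_i^3-\bar z_i^3}\varpi,\qquad t=\frac{z_1z_2z_3-\bar z_1\bar z_2\bar z_3}\varpi,\qquad u_i=\frac{z_i^2\bar z_j\bar z_l-\bar z_i^2z_jz_l}\varpi,\\
H_i=z_i\bar z_i,\qquad U_i=z_i^3+\bar z_i^3,\qquad t'=z_1z_2z_3+\bar z_1\bar z_2\bar z_3,\qquad\Delta=t^3-a_1a_2a_3.
\end{gather*}
An automorphism of $\overline\Q$ acts by a product of substitutions of three kinds:
\begin{itemize}
\item $(z_i,\bar z_i)\mapsto(\omega_iz_i,\omega_i^{-1}\bar z_i)$, where $\omega_i^3=\omega_1\omega_2\omega_3=1$;
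\item $z_1\leftrightarrow\bar z_1$, $z_2\leftrightarrow\bar z_3$, $z_3\leftrightarrow\bar z_2$, $\varpi\mapsto-\varpi$;
\item $z_2\leftrightarrow z_3$, $\bar z_2\leftrightarrow\bar z_3$.
\end{itemize}
Each of the last two negates $\sqrt{k_1k_2}$. Hence $t,t',\Delta$ and the quantities with index $1$ are rational, while $(a_2,a_3)$, $(u_2,u_3)$, $(H_2,H_3)$ and $(U_2,U_3)$ lie in $\cK$. Their denominators divide a fixed power of $6k_1k_2$, because at the other primes $\cK$ is unramified and $\varpi$ has valuation $0$ or $1/2$. Expanding the definitions gives
\begin{gather}
tu_i^2-a_iu_ju_l=\Delta H_i,\label{e:I1}\\
2u_iH_i=a_it'-tU_i,\label{e:I2}\\
u_1\bar z_2z_3+u_2\bar z_3z_1+u_3\bar z_1z_2=0=u_1z_2\bar z_3+u_2z_3\bar z_1+u_3z_1\bar z_2.\label{e:I3}
\end{gather}

By the same Galois action and \eqref{e:int}, there are $v^*,w^*\in\frac16\Z^2$ with
\begin{equation}\label{e:star}
(z_f,\bar z_f)(v^*)=(\bar z_2\bar z_3,z_2z_3),\qquad(z_g,\bar z_g)(w^*)=(\bar z_2z_3,z_2\bar z_3).
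\end{equation}
They satisfy $t=\pm[v,v^*]/3$ and
\begin{gather}
P_f(v^*)=P_g(w^*)=H_2H_3,\qquad U_f(v^*)-U_g(w^*)=\varpi^2a_2a_3,\label{e:I4}\\
a_2U_3-a_3U_2=\pm2\sqrt{k_2/k_1}\,g(w^*).\label{e:I5}
\end{gather}

\subsection{Counting the cuspidal pairs}

\begin{proposition}\label{p:cusp}
The number of cuspidal pairs whose two cubic fields are not isomorphic is $\lle N/R^2$.
\end{proposition}

\begin{proof}
\emph{Step 1: the choice of $\xi$.} Each cuspidal pair has a vector $\xi\in\cM$ with
\begin{equation}\label{e:xi}
0<r_2,r_3\lle1,\qquad r_2r_3\lle1/R.
\end{equation}
This is clear if $\cK$ is a field. Otherwise $\cM$ is the sum of two lattices of rank two. Each has covolume $\gge B^2$, since the square of its determinant is a non-zero integer in $\varpi^2\Q^{*2}$. So each has covolume $\lle B^2$, and we take the sum of their shortest vectors.

By Minkowski's theorem we can multiply $\xi$ by an element of $\cK^*$ with components $\lle1$, so that $\cO\xi$ has index $\lle1$ in $\cM\cap\cK\xi$. This preserves \eqref{e:xi}. Let $Q$ be $30k_1k_2$ times this index. Some automorphism swaps $z_i^3$ with $\bar z_i^3$ for both $i=2,3$. Hence $H_2H_3$ is a non-zero integer, and $r_2r_3\geq B^{-2}$. It follows that $f(v^*)g(w^*)\neq0$. Also $a_2a_3\neq0$, for otherwise \eqref{e:I4} would make the two cubic fields isomorphic.

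Extend $v_p$ to $\overline\Q$ and let $c_i=\min(v_p(z_i),v_p(\bar z_i))$ for $i=2,3$. This is determined by $H_i$ and $U_i$, so it depends only on a prime of $\cO$. Our normalisation gives $c_i\ll v_p(Q)$ if $p\mid Q$, and $c_i<1$ otherwise. If $p\nmid Qn$, the coefficients of $z_f,z_g$ generate an extension unramified at $p$, so $c_i=0$. If $p\mid n$ and $p\nmid Q$, inertia swaps $z_i^3$ with $\bar z_i^3$, so $v_p(z_i)=v_p(\bar z_i)\in\{0,1/2\}$.

\emph{Step 2: $\Delta$ as a cubic form in $v$.} We have
\[
\varpi^3\Delta=(z_2z_3z_1-\bar z_2\bar z_3\bar z_1)^3-(z_2^3-\bar z_2^3)(z_3^3-\bar z_3^3)(z_1^3-\bar z_1^3).
\]
The four coefficients with respect to $z_1,\bar z_1$ have no common zero on $\mathbb P^1\times\mathbb P^1$ in any characteristic other than $3$. Therefore the largest coefficient of $\Delta(v)$ is $\gge(Br_2r_3)^3$. For the same reason its content has valuation $O(v_p(Q))$ at $p\mid Q$, and valuation $0$ at $p\nmid Qn$.

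Let $m$ be the product of the primes $p\nmid Q$ that divide the content. Since $\Delta=t^3-a_2a_3f$ and $f$ is not a multiple of a cube modulo $p$, such a prime divides the linear form $t$. So $p$ divides $v^*$, whence $p^2\mid H_2H_3$ and $c_2=c_3=1/2$. From $2z_i^3=U_i+a_i\varpi$ we get $v_p(a_2)=v_p(a_3)=1$. Thus the content has valuation exactly $2$ at $p$. Moreover $v_p(u_i)\geq1/2$ for all $i$, so $p\mid u_i$.

\emph{Step 3: the choice of $v$.} Let $E$ be $Q$ times the numerator of $na_2a_3H_2H_3f(v^*)g(w^*)$. We choose $v=(x,1)$ with $1\leq x\leq X^\kappa$ so that:
\begin{itemize}
\item the value at $v$ of the primitive part of the quintic form $\Delta H_1$ is coprime to every prime $p\geq7$ dividing $E$, and has bounded valuation at $2$, $3$ and $5$;
\item $tu_1\neq0$ and $|\Delta|\gge(Br_2r_3)^3$.
\end{itemize}
Since $0<|E|\leq X^{O(1)}$, inclusion--exclusion gives $X^{\kappa-o(1)}$ values of $x$ that meet the first condition. By interpolation, the second excludes $O(1)$ values.

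Write $\Delta=cm^2\Delta'$, where the rational number $c$ is composed of primes dividing $Q$ and $\Delta'$ is a positive integer coprime to $E$. Then $|c|^{\pm1}\lle1$.

Let $p\mid\Delta'$. If $p\mid t$, then $p\mid a_1=f(v)$ and $v^*$ is a multiple of $v$ modulo $p$, contrary to $p\nmid f(v^*)$. So $t$ and the $a_i$ are units at $p$. If one $u_i$ were a non-unit, all would be by \eqref{e:I1}, and then \eqref{e:I2} and \eqref{e:I5} would give $p\mid g(w^*)$. So the $u_i$ are units too, and \eqref{e:I1} yields
\begin{equation}\label{e:root}
(u_i/u_1)^3\equiv a_i/a_1\pmod{\Delta'}\qquad(i=2,3).
\end{equation}
At the other primes we use \eqref{e:I1} and the fact that $\gcd(H_1,H_2H_3)$ is bounded. Altogether, $u=(u_1,u_2,u_3)$ has content $m$, up to a factor dividing a fixed power of $Q$ in numerator and denominator.

\emph{Step 4: the number of types.} The \emph{type} of a pair consists of $Q,m,t,a_1,a_2,a_3$, the dyadic ranges of $r_2$ and $r_3$, and the class of $(u_2/u_1,u_3/u_1)$ in $\cO/\Delta'\cO$. Fix $Q$, $m$ and the dyadic ranges, say with $r_2r_3\asymp\sigma$. The three non-zero numbers $a_1$, $t/m$ and $a_2a_3/m^2$ have a common denominator $Q^{O(1)}$, and they are $\lle B$, $B\sigma/m$ and $B^2\sigma^3/m^2$ respectively. The norm $a_2a_3$ leaves $\lle1$ choices for $(a_2,a_3)$. By \eqref{e:root} there are $\lle1$ residue classes. This gives
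\begin{equation}\label{e:types}
\lle B^4\sigma^4m^{-3}\text{ types.}
\end{equation}

\emph{Step 5: the pairs of one type.} The type and $u$ determine the pair up to $O(1)$ choices. Indeed, \eqref{e:I1} gives the $H_i$, and \eqref{e:I2} gives $a_1t'-tU_1\neq0$. Since
\[
a_1^2t'^2-t^2U_1^2=4a_1^2H_1H_2H_3-4t^2H_1^3,
\]
we obtain $t'$, then all the $U_i$, and then $\varpi^2=(U_1^2-4H_1^3)/a_1^2$. The field of $f$ is now determined by $H_1,U_1$, and that of $g$ by $P_g(w^*)=H_2H_3$ and $U_g(w^*)=(U_2U_3-\varpi^2a_2a_3)/2$.

Among the pairs of the given type fix one with $|u_1|$ maximal, and keep the notation $g,z_i,u$ for it. If $u'$ belongs to another pair of this type, put
\[
W=u_1'\bar z_2z_3+u_2'\bar z_3z_1+u_3'\bar z_1z_2,\qquad\overline W=u_1'z_2\bar z_3+u_2'z_3\bar z_1+u_3'z_1\bar z_2.
\]
Automorphisms act on $(W,\overline W)$ as on $(z_g,\bar z_g)$. So $(W,\overline W)=(z_g,\bar z_g)(w)$ for some $w\in\Q^2$. Both numbers are $\lle B^4\sigma^2$, so $|w|\lle B^3\sigma^2$.

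Now $u'$ is divisible by $m$, and it is congruent to a multiple of $u$ modulo $\Delta'$. By \eqref{e:I3} and \eqref{e:int} we have $w\in m\Delta'Q^{-O(1)}\Z^2$. As $m\Delta'\gge B^3\sigma^3/m$, there are $\lle(m/\sigma)^2$ possibilities for $w$.

The map $u'\mapsto(W,\overline W)$ has rank two, since $\pm\varpi u_1$ is one of its minors. Hence two vectors $u'$ with the same $w$ differ by $\lambda u$ with $\lambda\in\Q$. Here $|\lambda|\leq2$ by maximality, and $\lambda\in Q^{-O(1)}\Z$ by Step 3. So the type contains $\lle(m/\sigma)^2$ pairs. Multiplying by \eqref{e:types} and summing over $Q$, $m$ and the dyadic ranges completes the proof.
\end{proof}

\section{Isotropic planes}\label{s:planes}

\subsection{Frames}
Let $q(x)=\frac12\tr x^2$. A \emph{frame} is a pair $A_1,A_2$ of traceless $3\times3$ matrices such that $q$ vanishes on all $A(w)=w_1A_1+w_2A_2$. Then $A(w)^3$ is the scalar $g_0(w)=\det A(w)$. Put $C=A_1A_2-A_2A_1$, and let $\theta^3-3P_0\theta+U_0$ be its characteristic polynomial. The next lemma is a version of the structure theorem for the Clifford algebra of a binary cubic form \cite{Ha,WW}.

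\begin{lemma}\label{l:frames}
Work over a strictly henselian local ring in which $6$ is a unit, and consider only those $g_0$ that have a simple root in the residue field. Then the conjugacy classes of frames correspond bijectively to the triples $(g_0,P_0,U_0)$ with $\Disc g_0=U_0^2-4P_0^3$. The stabilisers in $\mathrm{PGL}_3$ are trivial.
\end{lemma}

\begin{proof}
The assertion is compatible with the action of $\mathrm{GL}_2$ on $w$. So we may assume that the coefficients of $x^3$ and $x^2y$ in $g_0$ are $0$ and $1$. Then $A_1^3=0$ and $\tr A_1^2A_2=1$, so $A_1$ is regular nilpotent. Let the row vector $e_3$ generate its left kernel. In the basis $e_3A_2$, $e_3A_2A_1$, $e_3$, which is canonical up to a scalar, the conditions on a frame give
\[
A_1=\begin{pmatrix}0&1&0\\0&0&1\\0&0&0\end{pmatrix},\quad
A_2=\begin{pmatrix}\alpha&\beta&-\alpha^2\\0&-\alpha&\gamma\\1&0&0\end{pmatrix},\quad
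C=\begin{pmatrix}0&-2\alpha&\gamma-\beta\\1&0&\alpha\\0&-1&0\end{pmatrix}
\]
with $\alpha,\beta,\gamma$ arbitrary. The lemma follows, since
\[
g_0=y\big((x+\beta y)(x+\gamma y)-\alpha^3y^2\big),\qquad P_0=-\alpha,\qquad U_0=\gamma-\beta.\qedhere
\]
\end{proof}

We record two special cases. If $g_0=x^2y$ and $(P_0,U_0)=(b_0^2,2b_0^3)$, then $\alpha=-b_0^2$ and $\gamma=-\beta=b_0^3$. Multiplying out gives
\begin{equation}\label{e:glue}
CA_2+A_2C+b_0A_2=-b_0(C-b_0)(C+2b_0).
\end{equation}

Next let $\Disc g_0\neq0$, over an algebraically closed field of characteristic zero. Change the variable $w$ so that $g_0$ is diagonal. By Lemma \ref{l:frames} the frame is conjugate to
\begin{equation}\label{e:diag}
A_1=x_1E_{23}+x_2E_{31}+x_3E_{12},\qquad A_2=y_1E_{32}+y_2E_{13}+y_3E_{21}.
\end{equation}
Here $C=\mathrm{diag}(c_1,c_2,c_3)$, $3x_iy_i=c_{i+1}-c_{i+2}\neq0$, and $g_0=x_1x_2x_3x^3+y_1y_2y_3y^3$. If $\Pi$ is the plane spanned by the frame, one reads off that
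\begin{equation}\label{e:perp}
\Pi^\perp=\Pi\oplus\{\text{traceless polynomials in }C\}\oplus\{CA(w)+A(w)C\}.
\end{equation}

\subsection{A unitary form}
Fix a positive integer $a$. Let $\delta=\sqrt{-3k_2/k_1}$ and $F=\Q(\delta)$. The field $F$ is imaginary; $2$ is inert in it and $3$ is ramified. Equip $F\oplus F^2$ with the isotropic Hermitian form $\bar xx'+[\bar u,u']/a\delta$, and let $H$ be its projective unitary group. The traceless self-adjoint matrices form a rational space $V$ of dimension $8$. They are the matrices
\[
x=\begin{pmatrix}-2\tau&[\bc-a\delta\be,\,\cdot\,]/a\delta\\ \bc+a\delta\be&\tau+\delta M\end{pmatrix},\qquad\tau\in\Q,\quad M\in\mathfrak{sl}_2(\Q),\quad\bc,\be\in\Q^2,
\]
and we have
\begin{align}
q(x)&=3\tau^2-\delta^2\det M+2[\bc,\be],\label{e:q}\\
a\det x&=[\bc,M\bc]-a^2\delta^2[\be,M\be]-2a\tau\big(\tau^2+\delta^2\det M+[\bc,\be]\big).\label{e:det}
\end{align}
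Let $\Lambda$ be the lattice on which $\tau,M,\bc,\be$ are integral. Its completion $\Lambda_p$ is self-dual for all $p\nmid6k_1k_2$, including the primes dividing $a$. The form $q$ has signature $(4,4)$.

The \emph{invariants} $(g,P,U)$ of a frame in $V$ are defined by
\[
g=-\tfrac13a\delta^2g_0,\qquad\Theta=a\delta C\in V,\qquad\det(\theta-\Theta)=\theta^3-3P\theta+U.
\]
If we write $\Disc g=k_2n$, the relation of Lemma \ref{l:frames} becomes
\begin{equation}\label{e:syz}
4P^3-U^2=27a^2k_1n.
\end{equation}
This is exactly the relation satisfied by a form $f$ with leading coefficient $a$ and discriminant $k_1n$.

\begin{lemma}\label{l:exist}
Let $p\nmid6ak_1k_2$, and let $(g,P,U)$ be a triple over $\Z_p$ that satisfies \eqref{e:syz}, with $p^2\nmid n$. Then it belongs to a frame in $\Lambda_p$, which is unique up to $H(\Z_p)$.

If $f,g$ represent a pair and $f,P_f,U_f$ have leading coefficients $a,P,U$, then $(g,P,U)$ belongs to a frame in $V(\Q)$.
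\end{lemma}

\begin{proof}
By Lemma \ref{l:frames}, the frames with given invariants form an $H$-torsor. Lang's theorem and Hensel's lemma give the first assertion.

For the second, twisting by the torsor realises the frame in a central simple $F$-algebra of degree $3$ with a unitary involution. Such an algebra splits at the places that do not split in $F$, and it splits at $p\nmid6ak_1k_2$ by the first assertion. Any remaining prime divides $a$ or $\gcd(k_1,k_2)$. Then $f$ has a root in $\Q_p$, so $\Theta$ has a rational eigenvalue and the algebra again splits.

Hence the algebra is $M_3(F)$, and the involution comes from a ternary Hermitian form. This form is indefinite, because $q$ is isotropic. It is therefore isotropic, and so similar to ours.
\end{proof}

For such a frame, with $b,c$ the middle coefficients of $f$, we define elements of $V$ by
\[
\Theta(v)=v_1\Theta+v_2\Big(\frac{(\Theta-b)(\Theta+2b)}{3a}+2c\Big),\qquad\Xi(w)=\Theta A(w)+A(w)\Theta.
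\]
By \eqref{e:perp} they span $\Pi^\perp$ modulo $\Pi$.

\subsection{Measures}
Let $Y\subset\bigwedge^2V$ be the variety of non-zero vectors $\y=A_1\wedge A_2$ coming from frames. It is the minimal nilpotent orbit of $G=\mathrm{Spin}(q)$, of dimension $10$. The functions $P,U,n$ are defined on $Y$. By Lemma \ref{l:frames}, over a field of characteristic zero, the $H$-orbits with given $P,U$ and $n\neq0$ inject into the $\SL_2$-classes of forms $g$, and the stabilisers agree.

Consider first the split model $V=\mathfrak{sl}_3$. The invariant volume form $\omega_Y$ is the fifth power of the Kirillov form, so it is homogeneous of degree $5$. So is $dP_0\wedge dU_0$. Away from $U_0^2=4P_0^3$, the ratio of $\omega_Y$ to $\omega_H\wedge dP_0\wedge dU_0$ is an invertible function of $P_0,U_0$ of degree $0$. It is therefore constant, and we scale $\omega_H$ to make it $1$.

Our $V$ is a twist of the split model, and the two volume forms become rational after multiplication by powers of $\delta$. By the product formula they define the Tamagawa measures. At each place $v$ we obtain
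\begin{equation}\label{e:weyl}
\int_{Y(\Q_v)}\Phi=|a\delta|_v^{-5}\iint\sum_{\y}\frac1{\#H_\y(\Q_v)}\int_{H(\Q_v)}\Phi(h^{-1}\y)\,dh\,dP\,dU,
\end{equation}
where $\y$ runs through the orbits above $(P,U)$. For $p\nmid6k_1k_2$, the set $Y_p$ of primitive vectors of $\bigwedge^2\Lambda_p$ in $Y(\Q_p)$ has volume $1+O(p^{-2})$. The same holds for $H(\Z_p)$ if also $p\nmid a$. For large $p\nmid k_1k_2$, the lattice $\delta\Lambda_p$ has volume $1$ in the Lie algebra of $H$.

The group $G$ is transitive on $Y(\Q)$ and on $Y(\A)$. This follows from Witt's theorem, because the orthogonal group of $\Pi^\perp/\Pi$, which is isotropic, realises all determinants and spinor norms. The stabiliser is an extension of $\SL_2\times\mathrm{Spin}_4$ by a unipotent group. Both it and $G$ have Tamagawa number $1$. Hence \cite{We}
\begin{equation}\label{e:siegel}
\int_{G(\Q)\backslash G(\A)}\vartheta_\Phi=\int_{Y(\A)}\Phi,\qquad\text{where }\vartheta_\Phi(\gamma)=\sum_{\y\in Y(\Q)}\Phi(\gamma^{-1}\y).
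\end{equation}

The fundamental group of $H$ has order $3$, so $H\to\mathrm{SO}(q)$ lifts to $G$. Since $F\neq\Q$, this fundamental group has no non-trivial rational character. By Ono's formula \cite{On} and the Hasse principle, $H$ also has Tamagawa number $1$.

\subsection{Local weights}\label{s:local}
Write $a=a_0a'$, where $a_0$ is the part of $a$ composed of primes that are at most $Z$ or divide $k_1k_2$. From now on $Q=6k_1k_2a_0$. We assume that
\begin{equation}\label{e:gooda}
Q\lle1,\qquad a'\text{ is square-free},\qquad B\lle a\lle B.
\end{equation}

Let $m_p(P,U)$ count the forms $f$ over $\Z_p$ with given $a,P,U$ and with $\Disc f\in k_1\cN_p$, up to the substitutions $x\mapsto x+jy$. Put $w_p(\y)=m_p(P,U)$ if $\y$ comes from a frame whose $g$ is integral, and $w_p(\y)=0$ otherwise. Let
\[
\sigma_p(a)=\vol\{(b,c,d)\in\Z_p^3:\Disc f\in k_1\cN_p\},\qquad I_p=|a\delta|_p^{-5}|27a^2|_p\,\sigma_p(a).
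\]
The map $(c,d)\mapsto(P,U)$ has Jacobian $-81a^3$, and $b$ is taken modulo $3a$. So $\iint m_p=|27a^2|_p\sigma_p(a)$. By \eqref{e:mass} and \eqref{e:weyl}, a function on $Y(\Q_p)$ whose orbital integrals equal $w_p$ has integral at most $I_p$.

\subsubsection*{Primes not dividing $aQ$}
Let $\Phi_p^\flat=\mathbf 1_{Y_p}/\vol H(\Z_p)$, and let $\Phi_p$ be its restriction to $p^2\nmid n$. By Lemma \ref{l:exist} and \S\ref{s:forms}, an orbit with $w_p\neq0$ meets $Y_p$ in exactly one $H(\Z_p)$-orbit, and its stabilisers there lie in $H(\Z_p)$. Hence the orbital integrals of $\Phi_p$ equal $w_p$, and
\begin{equation}\label{e:goodp}
\int\Phi_p=I_p=1+O(p^{-2}),\qquad\int\Phi_p^\flat=1+O(p^{-2}).
\end{equation}

\subsubsection*{Primes dividing $Q$}
Call a $p$-adic quantity \emph{bounded} if its absolute value is at most $|Q|_p^{-O(1)}$.

\begin{lemma}\label{l:bad}
For $p\mid Q$ there is a function $\Phi_p\geq0$ whose orbital integrals equal $w_p$. It has bounded support, is periodic modulo $Q^{O(1)}$, and is at most $|Q|_p^{-O(1)}$. A frame with $g$ integral and $\Phi_p(A_1\wedge A_2)\neq0$ is bounded.
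\end{lemma}

\begin{proof}
Let $w_p(\y)\neq0$, and take a frame for $\y$ with $g$ integral. Then $g,P,U$ and $1/\Disc g$ are bounded. We need two facts.

First, the orbit of $\y$ contains a bounded vector. By \eqref{e:cardano} and \eqref{e:diag}, the frame is conjugate over $\overline\Q_p$ to a bounded one. So the matrices $Q^{O(1)}A_i$ preserve a lattice. If $p$ splits in $F$ we are done, as $H(\Q_p)=\mathrm{PGL}_3(\Q_p)$. Otherwise take an invariant lattice $L$ that is maximal subject to lying in its dual $L^\#$, which is also invariant. Let $l$ be minimal with $p^lL^\#\subset L$. If $l\geq2$, then $L+p^{l-1}L^\#$ contradicts maximality. So $L$ has index $p^{O(1)}$ in a maximal integral lattice. All maximal integral lattices are isometric \cite{Ja}, and one of them is at bounded distance from the standard lattice. This proves the first fact.

Second, if $\y$ and $h^{-1}\y$ are bounded, then so are the frame, its translate by $h^{-1}$, and $h$. Indeed, a bounded $\y$ comes from some bounded frame. Its cubic form is bounded and is $\SL_2$-equivalent to $g$, so the change of basis is bounded by \eqref{e:cardano}. This bounds both frames. Further, a frame with $\Disc g\neq0$ acts irreducibly, since an invariant line or plane would make $g_0$ a cube. So the words of length at most $8$ in $A_1,A_2$ span all matrices. By the Nullstellensatz, some nine of them have a determinant with bounded inverse. This bounds $h$.

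Now take a bounded ball that meets every orbit with $w_p\neq0$. Let $\Phi_p$ be its indicator function, multiplied by $w_p$ and divided by its own orbital integral. That integral is at least $|Q|_p^{O(1)}$, since a congruence subgroup of level $Q^{O(1)}$ preserves the ball. It is periodic modulo $Q^{O(1)}$ by the second fact, and so is $w_p$ by Hensel's lemma.
\end{proof}

\subsubsection*{Primes dividing $a'$}
Put $\Phi_p=p^3(1-p^{-2})^{-1}\mathbf 1_{Y_p}$. Since $p\,\|\,a$ we have $\sigma_p(a)=1+O(p^{-2})$, and so
\begin{equation}\label{e:ap}
\int\Phi_p=I_p(1+O(p^{-2})).
\end{equation}

\begin{lemma}\label{l:level}
Let $p\mid a'$, and take a frame in $V(\Q)$ as in Lemma \ref{l:exist}, with $p\nmid n$. Then $w_p(\y)=1$. Moreover there is a set $\Omega_p\subset H(\Q_p)$ with $\int_{\Omega_p}\Phi_p(h^{-1}\y)\,dh\geq1$, such that $A(w)$, $\Theta(v)$ and $\Xi(w)$ lie in $h\Lambda_p$ for all $h\in\Omega_p$ and $v,w\in\Z_p^2$.
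\end{lemma}

\begin{proof}
As $p\nmid\Disc f$, the coefficient $b$ is a unit and $b\equiv U/2P$. This gives $w_p(\y)=1$.

We construct a model of the frame inside $\Lambda_p$. Define $M_g(w)\in\mathfrak{sl}_2$ by $[u,M_g(w)u]=\frac13\partial_wg(u)$. For units $\beta,\lambda\in\Z_p$ put
\[
\gamma=\mathrm{diag}(\beta,1),\qquad\nu=\delta^2\lambda^2/36\beta,\qquad\epsilon=-3a^2\delta^2\nu^2\Disc g,
\]
and let $A(w)$ have the coordinates
\[
\tau=0,\qquad M=\lambda\gamma M_g(w)\gamma^{-1},\qquad\bc=\gamma w,\qquad\be=\nu\gamma J_gw.
\]
To compute with it, we may assume over an unramified extension that $g=\alpha_1x^3+\alpha_2y^3$. Then
\[
M_g(x,y)=\begin{pmatrix}0&-\alpha_2y\\ \alpha_1x&0\end{pmatrix},\qquad J_g=-9\alpha_1\alpha_2\,\mathrm{diag}(1,-1).
\]
By \eqref{e:q} and \eqref{e:det}, this is a frame with cubic form $-\frac13\delta^2\beta\lambda(1-\epsilon)g$. Its matrix $\Theta$ is block diagonal, has first entry $2\beta(1+\epsilon)$, and is congruent to $\mathrm{diag}(2\beta,-\beta,-\beta)$ modulo $p$.

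The polynomial $\theta^3-3P\theta+U$ has a simple root $\theta_0\equiv-2b$. By Hensel's lemma we can choose $\beta,\lambda$ so that the cubic form is $g$ and the first entry of $\Theta$ is $\theta_0$. The characteristic polynomial of $\Theta$ is then $\theta^3-3P'\theta+U'$ with $P'\equiv P$. It has the root $\theta_0$, and it has the required discriminant by \eqref{e:syz}. This discriminant equals $27(\theta_0^2-P')^2(4P'-\theta_0^2)$, whose derivative in $P'$ is a unit. Hence $(P',U')=(P,U)$, and the model is $H(\Q_p)$-conjugate to the given frame. The congruence for $\Theta$, with $\beta\equiv-b$, shows that $\Theta(v),\Xi(w)\in\Lambda_p$ in the model.

It remains to find a subgroup of volume $p^{-3}(1-p^{-2})$ that preserves $\Lambda_p$; we can then take one of its cosets for $\Omega_p$. Let $\mathfrak A$ be the order of integral matrices whose lower left block is divisible by $p$, and let $\mathfrak P$ be its radical. Then
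\[
V\cap\mathfrak A\subset\Lambda_p\subset\mathfrak P^{-1},
\]
and $V\cap\mathfrak P$ is the sublattice of index $p^6$ given by $\tau\equiv0$, $M\equiv0$, $\bc\equiv0$. The group $\exp(\delta V\cap\mathfrak P)$ has volume $p^{-6}$, and it acts trivially on $\mathfrak P^{-1}/\mathfrak A$, so it preserves $\Lambda_p$. It is normalised by $\SL_2(\Z_p)$, embedded in the lower right block, which also preserves $\Lambda_p$. The product of the two groups has volume $p^{-6}\#\SL_2(\mathbb F_p)$, as required.
\end{proof}

\subsubsection*{The real place}
Let $\psi\geq\mathbf 1_I$ be smooth and supported within $N/\cL$ of $I$, with $\psi^{(j)}\ll_j(\cL/N)^j$. Fix a smooth $\varphi\geq0$ supported in $(1,2)\times(-1,1)$, normalised by
\[
\int_{\R^2}\varphi(f(v),U_f(v))\,dv=\zeta(2)
\]
for the real forms $f$ of discriminant $\pm1$. Put $T=\cL^3$. With $n$ defined by \eqref{e:syz}, set
\[
w_\infty(a,P,U)=\frac{\psi(n)}{T^2}\,\varphi\Big(\frac a{T^3|k_1n|^{1/4}},\frac U{T^3|k_1n|^{3/4}}\Big).
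\]

Identify $V\otimes\R$ with the space $V_0$ of traceless self-adjoint matrices for a fixed Hermitian form of signature $(2,1)$. Then $H(\R)$ becomes a fixed group $H_0=\mathrm{PU}(2,1)$. We also fix a Euclidean norm on $V_0$.

Let $\varsigma=T(k_1N)^{1/4}/|a\delta|$, so that $\varsigma^{\pm1}\lle1$. On the support of $w_\infty$, the invariants $(P_0,U_0)$ of $\y/\varsigma$ lie in a fixed compact set on which $U_0^2\neq4P_0^3$. Fix $\Phi_0\in C_c^\infty(Y(\R))$, non-negative and with orbital integrals $1$ above this set. Then
\[
\Phi_\infty(\y)=w_\infty(a,P,U)\,\Phi_0(\y/\varsigma)
\]
has orbital integrals $w_\infty$, and its derivatives of any fixed order are $\lle1$. By \eqref{e:weyl},
\begin{equation}\label{e:inf}
\int\Phi_\infty\leq|a\delta|^{-5}\rho\iint w_\infty\,dP\,dU.
\end{equation}

\subsection{Non-cuspidal pairs stay out of the cusp}
To $\gamma\in G(\A)$ we attach the lattice
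\[
\Lambda_\gamma=\gamma_\infty^{-1}\big(V(\Q)\cap\gamma_{\rm fin}\widehat\Lambda\big)\subset V_0,\qquad\widehat\Lambda=\prod_p\Lambda_p.
\]

\begin{lemma}\label{l:height}
Let $f,g$ represent a pair that is not cuspidal. Suppose that $f$ has leading coefficient $a$ and that $\gcd(a',n)=1$. Take a frame as in Lemma \ref{l:exist}. Let $h\in H(\A)$ satisfy $\Phi_v(h_v^{-1}\y)\neq0$ for all places $v$, and $h_p\in\Omega_p$ for $p\mid a'$. Then $\Lambda_h$ has height $\lle R^6$.
\end{lemma}

\begin{proof}
We work with the lattice $L=V(\Q)\cap h_{\rm fin}\widehat\Lambda$ and the norm $\|x\|=|h_\infty^{-1}x|$. The vector $h_\infty^{-1}\y$ has length $\asymp\varsigma$. So it comes from a frame of size $\lle1$, whose cubic form has coefficients $\lle B$. By \eqref{e:cardano}, the substitution carrying this form to $g$ has entries $\lle1$. Hence
\[
\|A(w)\|\lle|w|\lle\|A(w)\|,\qquad\|\Theta(v)\|\lle B|v|,\qquad\|\Xi(w)\|\lle B|w|.
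\]
By \S\ref{s:local}, these vectors lie in $Q^{-O(1)}L$ when $v,w\in\Z^2$.

Suppose that $x\in L$ is non-zero and $\|x\|\leq X^{-C\kappa}R^{-6}$, with $C$ large. The numbers $\tr(xA_i)$ are very small and have denominator $Q^{O(1)}$, so they vanish. Thus $x\in\Pi^\perp$.

Let $p\mid n$ and $p\nmid Q$, so that $p\nmid a$. Define $v_0,w_0$ modulo $p$ by $[v_0,\cdot\,]=\ell_f$ and $[w_0,\cdot\,]=\ell_g$. We claim that
\begin{equation}\label{e:claim}
\tr(x\Theta(v_0))\equiv\tr(x\Xi(w_0))\pmod p.
\end{equation}
We check this over $\overline{\mathbb F}_p$. After a shear in the variables of $f$ we may assume that $c=d=0$. Then $v_0=(0,-b)$ and
\[
\Theta(v_0)=-b(\Theta-b)(\Theta+2b)/3a.
\]
After a unimodular change of $w$ we may assume that $g_0=w_1^2w_2$. Then $w_0=(0,a\delta^2/3)$. Now \eqref{e:glue}, with $b=a\delta b_0$, shows that $\Xi(w_0)-\Theta(v_0)$ is a multiple of $A_2$. This proves \eqref{e:claim}.

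For $\xi\in\cM$, with $v^*,w^*$ as in \eqref{e:star}, consider
\[
\mathcal E(\xi)=\frac1n\tr\big(x\,\Theta(J_fv^*)-x\,\Xi(J_gw^*)\big).
\]
At a prime as above, \eqref{e:ell} and \eqref{e:I4} give $\ell_f(v^*)\equiv\ell_g(w^*)$. Moreover $J_fv^*\equiv2\ell_f(v^*)v_0$ and $J_gw^*\equiv2\ell_g(w^*)w_0$. By \eqref{e:claim}, $\mathcal E(\xi)$ therefore has denominator $Q^{O(1)}$.

If $r_2,r_3\lle R^3$, then $|v^*|,|w^*|\lle BR^6$ and $|\mathcal E(\xi)|\lle R^6\|x\|$, so $\mathcal E(\xi)=0$. We apply this to the vectors in \eqref{e:round} and to their pairwise sums. It follows that the quadratic form $\mathcal E$ vanishes identically. The four coordinates of $v^*,w^*$ are linearly independent quadratic forms in $\xi$. So $x$ is orthogonal to every $\Theta(v)$ and every $\Xi(w)$, and \eqref{e:perp} gives $x=A(w)$ for some $w\in\Q^2$.

Finally, the cubic form $a\det$ takes values in $k_1^{-1}\Z$ on $L$, by \eqref{e:det}. So $Q^{O(1)}g$ is integral on $\Z^2+\Z w$. Since $\Disc g$ is fundamental, $w$ has denominator at most $Q^{O(1)}$. Hence $\|x\|\gge1$, a contradiction.
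\end{proof}

\section{The correlation estimate}\label{s:equi}

\subsection{Equidistribution}
We keep the assumption \eqref{e:gooda}. Let $R_1\lle R^6$ be the bound in Lemma \ref{l:height}. Let $0\leq\Psi\leq1$ be a smooth function of the lattice $\Lambda_\gamma$, with bounded derivatives, which equals $1$ up to height $R_1$ and vanishes above height $2R_1$.

\begin{lemma}\label{l:equi}
There is an absolute constant $\eta>0$ with the following property. Let $Q_1\lle1$ be a multiple of $Q$. Let $\Phi=\Phi_\infty\Phi_{\rm fin}$, where $|\Phi_{\rm fin}|\leq1$ and $\Phi_{\rm fin}$ is supported in $Q_1^{-1}\bigwedge^2\widehat\Lambda$. Suppose that $\Phi_{\rm fin}$ is invariant under those isometries of $\widehat\Lambda$ that are scalar modulo $Q_1$. Then
\[
\Big|\int_{H(\Q)\backslash H(\A)}\Psi\vartheta_\Phi-\int_{G(\Q)\backslash G(\A)}\Psi\vartheta_\Phi\Big|\lle R^{O(1)}X^{-\eta}.
\]
\end{lemma}

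\begin{proof}
\emph{Passing to a fixed space.} Let $e_1,\dots,e_8$ be a basis of $\Lambda$ and let $e_9=e_1+\dots+e_8$. Consider the ten lattices $\Lambda$ and $Q_1\Lambda+\Z e_i$. An automorphism of $\widehat\Lambda$ that preserves all their completions is scalar modulo $Q_1$. Transporting these lattices as in the definition of $\Lambda_\gamma$ gives a map $G(\Q)\backslash G(\A)\to\mathcal X$.

By strong approximation, the image is a single closed orbit $\mathcal Y$ of the diagonal group $G_0=\mathrm{SO}(4,4)^\circ$. The function $\Psi\vartheta_\Phi$ descends to a compactly supported function on $\mathcal Y$, whose derivatives of any fixed order are $\lle R^{O(1)}$. The image of $H(\Q)\backslash H(\A)$ is a finite union of closed orbits $H_0x$, and it is enough to treat one of them. The group $H_0$ acts absolutely irreducibly on $V_0$, so Theorem \ref{t:EMV} applies.

\emph{The orbit is large.} Let $x$ come from $h\in H(\A)$. Let $\Lambda'\subset\Lambda$ be the sublattice $\bc\equiv0\pmod{a'}$, and let $\Gamma,\Gamma'\subset H(\Q)$ be the stabilisers of $h_{\rm fin}\widehat\Lambda$ and $h_{\rm fin}\widehat{\Lambda'}$. Modulo $p\mid a'$, the cubic form \eqref{e:det} is $[\bc,M\bc]$, whose singular locus is $\bc=0$. Hence $\Gamma\subset\Gamma'$.

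For $p\mid a'$, the matrices $\mathrm{diag}(u^{-2},u,u)$, with $u$ a unit of norm $1$ in $F\otimes\Q_p$, preserve $\Lambda'_p$. They preserve $\Lambda_p$ only if $u^6\equiv1\pmod p$. Strong approximation for the special unitary group now gives
\[
[\Gamma':\Gamma]\geq\prod_{p\mid a'}\frac{p-1}6\geq a'^{1/2}.
\]
The covolumes of lattices in $H_0$ are bounded below \cite{KM}, and $a'\gge X^{1/8}$. So $H_0x$ has volume larger than $\mathsf V=X^{1/20}$.

\emph{The sheets of $\mathcal Y$ are separated.} Take two points of $\mathcal Y$ of height at most $R_2$, where $R_2\geq1$. Suppose that they differ by $(\gamma_0,\dots,\gamma_9)$, within $(Q_1R_2)^{-C}$ of the identity, with $C$ large. In each tuple, suitably scaled, every lattice lies between the first one and $Q_1$ times it, and $q$ has denominator $k_1$ on the first one. Testing on reduced bases shows that all the $\gamma_i$ are equal and preserve $q$. So the displacement lies in $G_0$.

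The same holds on the orbit of the normaliser of $G_0$, whose elements have the form $(\pm\gamma,\dots,\pm\gamma)$ with $q\circ\gamma=\pm q$. We can thus extend any function on $\mathcal Y$ supported at height at most $R_2$ to $\mathcal X$, using a transversal cut-off of width $(Q_1R_2)^{-O(1)}$. This multiplies the bounds for its derivatives by $(Q_1R_2)^{O(1)}$.

\emph{The intermediate group.} Let $S$ be given by Theorem \ref{t:EMV} for our value of $\mathsf V$. Extend in this way a cut-off function for $\mathcal Y\cap\mathcal X_0$; its Sobolev norm is $\lle1$. As $\kappa$ is small, it follows that $\nu_{Sx}$ gives mass at least $4/5$ to a neighbourhood of width $Q_1^{-O(1)}$ of a compact part of $\mathcal Y$.

Suppose that the Lie algebra of $S$ were not contained in that of $G_0$. There are finitely many possible $S$, so by the separation of the sheets ten $S$-translates of this neighbourhood would be disjoint. This is impossible, so $S^\circ\subset G_0$.

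The complement of $\mathfrak{sl}_3$ in $\mathfrak{so}_8=\bigwedge^2\mathfrak{sl}_3$ is the sum of $\mathrm{Sym}^3$ and its dual. For $H_0$ these two are complex conjugate, so the complement is irreducible over $\R$. Hence $S^\circ$ is $H_0$ or $G_0$, and the volume bound excludes $H_0$. Thus $Sx$ is a finite union of $G_0$-orbits of equal measure, and $\mathcal Y$ carries more than half of the total. So $Sx=\mathcal Y$. The lemma follows on applying Theorem \ref{t:EMV} to the extension of $\Psi\vartheta_\Phi$.
\end{proof}

\subsection{Proof of Proposition \ref{p:corr}}
The sum to be bounded is the number of pairs. Pairs with isomorphic fields occur only if $k_1=k_2$, and Lemma \ref{l:first} shows that there are $O(N)$ of them. By Proposition \ref{p:cusp}, there are $\lle N/R^2$ other cuspidal pairs. Let $\mathcal T$ be the number of pairs that are not cuspidal.

\emph{Choosing the leading coefficient.} Let $f$ satisfy the bound in (T1). By \eqref{e:cardano}, it is a scalar multiple of a fixed real form composed with an element of $\SL_2(\R)$ of norm $O(\cL)$. Counting primitive lattice points gives
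\[
\sum_{v\in\Z^2\ \rm primitive}w_\infty(f(v),P_f(v),U_f(v))=\psi(n)\big(1+O(1/\cL)\big).
\]
The primitive vectors with $f(v)>0$ correspond to the members of the class of $f$ with $0\leq b<3a$. On the support of $w_\infty$, such a member has $a\asymp T^3(k_1N)^{1/4}$, and its other coefficients are $O(a)$. So (T2) gives \eqref{e:gooda} and $\gcd(a',n)=1$. Hence
\[
\mathcal T\leq\big(1+O(1/\cL)\big)\sum_a\mathcal T_a,\qquad\mathcal T_a=\sum_{(f,g)}w_\infty(a,P,U).
\]
Here $a$ satisfies \eqref{e:gooda}, $f$ runs through the forms with leading coefficient $a$ and $0\leq b<3a$, and $g$ runs through classes, subject to $(f,g)$ representing a non-cuspidal pair.

\emph{Unfolding.} By Lemma \ref{l:exist}, each $(f,g)$ gives an $H(\Q)$-orbit of vectors $\y\in Y(\Q)$ with trivial stabiliser. The orbit determines $P$, $U$ and the class of $g$. It therefore arises at most $\prod_pw_p(\y)$ times. Let $\Phi=\prod_v\Phi_v$. The orbital integrals in \S\ref{s:local} and Lemma \ref{l:height} give
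\[
\mathcal T_a\leq\sum_{\y}\int_{H(\A)}\Psi(h)\Phi(h^{-1}\y)\,dh\leq\int_{H(\Q)\backslash H(\A)}\Psi\vartheta_\Phi,
\]
where $\y$ runs through the orbits that occur.

To obtain a function of small level, we use the majorant
\[
\prod_{p\nmid aQ}\Phi_p\leq\Bigg(\sum_{\substack{m\leq Z,\ \gcd(m,aQ)=1\\ m^2\mid n}}\mu(m)\Bigg)^2\prod_{p\nmid aQ}\Phi_p^\flat.
\]
Call the resulting function $\Phi^+\geq\Phi$. By \eqref{e:goodp}, $\int\Phi^+=(1+O(Z^{-1/2}))\int\Phi$. Expanding the square writes $\Phi^+$ as a sum of at most $Z^2$ functions. The finite part of each is $\lle B^3$, and after scaling it satisfies the hypotheses of Lemma \ref{l:equi} with $Q_1=Q^{O(1)}(mm')^2$.

We apply that lemma to each term and add the results. We then drop $\Psi$ by positivity and use \eqref{e:siegel}. By \eqref{e:goodp}, Lemma \ref{l:bad}, \eqref{e:ap}, \eqref{e:inf} and the product formula, we arrive at
\begin{equation}\label{e:Ta}
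\mathcal T_a\leq\big(1+O(Z^{-1/2})\big)\,\rho\prod_p\sigma_p(a)\iint\frac{w_\infty\,dP\,dU}{27a^2}+O\big(B^3R^{O(1)}X^{O(\kappa)-\eta}\big).
\end{equation}

\emph{The sum over $a$.} The main term of \eqref{e:Ta} is non-negative, so we may sum it over all $a$. If $p\mid6k_1k_2$, then $\sigma_p(a)$ has period $p^4$. For the other primes it depends only on $\min(v_p(a),2)$. It is $1+O(p^{-2})$ if $p^2\nmid a$, and $1+O(p^{-1})$ otherwise. So their product has the form $\sum_{l\mid a}\lambda(l)$ with $\lambda(l)\ll l^{-1/3}$.

By partial summation, up to an error $\lle NB^{-1/3}$, we may replace $\prod_p\sigma_p(a)$ by its mean and the sum over $a$ by an integral. The main terms then add up to $\rho$ times
\begin{equation}\label{e:vol}
\iiint\frac{w_\infty\,da\,dP\,dU}{27a^2}\ \prod_p\vol\{f\in\Z_p^4:\Disc f\in k_1\cN_p\}.
\end{equation}

The triple integral is the integral of $w_\infty$ over the real forms with $0\leq b<3a$. On the space of cubic forms, $df=c_0\,d\gamma\,d\!\Disc$ for some $c_0\in\Q^*$, where $d\gamma$ is the standard volume form of $\SL_2$. So this integral is $|c_0|\rho\zeta(2)k_1\int\psi$. By \eqref{e:mass}, the factor at $p$ is $|c_0k_1|_p(1-p^{-2})\vol\cN_p$. Hence \eqref{e:vol} equals
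\[
\rho\int\psi\ \prod_p\vol\cN_p=\rho\,\#(\cN\cap I)+O(N/\cL).
\]

\emph{Conclusion.} There are $\lle B$ values of $a$. Altogether, the number of pairs is at most
\[
\rho^2\,\#(\cN\cap I)+O\Big(N/\cL+\mathbf 1_{k_1=k_2}N+NX^{O(\kappa)}\big(R^{-2}+R^{O(1)}X^{-\eta}+B^{-1/3}\big)\Big).
\]
We take $R$ to be a sufficiently small fixed power of $X$, and then choose $\kappa$ small. The last term is now $O(N/\cL)$. This proves Proposition \ref{p:corr}, and with it Theorems \ref{t:moments}, \ref{t:mult}, \ref{t:four} and \ref{t:bil}.\qed

\end{document}
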